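\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title{Free groups generated by polynomial and rational germs}
\author{Claude}
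\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the relations that polynomials and rational functions can satisfy under composition and inversion. We prove that (1) the Morse polynomials of degree at least $12$ tangent to the identity are, all together, a basis of a free group, (2) any two distinct simple rational functions of degree at least $12$ tangent to the identity generate a free group of rank two, and (3) White's theorem on $x+1$ and $x^p$ holds with $x^p$ replaced by the germ at $+\infty$ of any real Morse polynomial of degree at least $12$ with positive leading coefficient. These follow from a description of the Galois groups and subfields attached to an arbitrary reduced word. By a separate arithmetic argument, we also show that $z+z^2$ and $z+z^3$ generate a free group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\parskip 5pt

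\section{Introduction}

Two unrelated functions of one variable are expected to generate a free group under composition, but this is hard to prove for any given pair. Answering a question of Friedman, White \cite{W} showed that $x+1$ and $x^p$ generate a free group when $p$ is an odd prime. His theorem was extended to other powers by Adeleke--Glass--Morley \cite{AGM} and Cohen \cite{C}, and Panazzolo \cite{Pan} treated words in M\"obius maps and the exponential. In all of this work, the algebraic functions involved are built from radicals.

For other polynomials, two kinds of result are available. First, there are generic constructions of free groups of germs \cite{MRR,CCGS}. These impose one condition for each word, and so do not decide a given pair. Second, the problem without inverses is solved: answering a question of Dinh, Jiang--Zieve \cite{JZ} classify the pairs of complex polynomials of degree at least two that generate a free \emph{semigroup}, and Hindes \cite{H} gives a criterion for more generators.

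The remaining problem is to decide when polynomials generate a free \emph{group}. Its natural home is the group $\Diff_1(\C,0)$ of holomorphic germs $z+O(z^2)$, said to be \emph{tangent to the identity}. There is no formal reason for freeness, since \'Ecalle--Vallet \cite{EV} construct pairs of formal germs of this shape whose group is neither abelian nor free. To our knowledge, it was not known whether freeness holds on any nonempty Zariski open set of pairs of polynomials of large degree, nor whether it holds for the pair $z+z^2$, $z+z^3$. We answer both questions positively.

\subsection{Free Bases}
A polynomial of degree $m$ is \emph{Morse} if it has $m-1$ distinct finite critical values. A rational function of degree $m$ is \emph{simple} if it has $2m-2$ distinct critical values. In each degree, both conditions are Zariski open and dense. Our first result needs no condition relating the generators to one another.

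\begin{theorem}[\ref{cor:poly}]\label{intro:poly}
The set of all Morse polynomials in $z+z^2\C[z]$ of degree at least $12$ is a basis of a free subgroup of $\Diff_1(\C,0)$.
\end{theorem}

For instance, the polynomials $z+z^m$ with $m\geq 12$ satisfy no relation. For rational functions, we must take into account the group $U=\{z/(1+az)\mid a\in\C\}$ of M\"obius maps tangent to the identity. Write $F(\cS)$ for the free group on a set $\cS$.

\begin{theorem}[\ref{thm:free}, \ref{cor:rational}]
Let $\cS$ be a set of simple rational functions of degree at least $12$, all tangent to the identity.
\begin{enumerate}
\item If the double cosets $UfU$, for $f\in\cS$, are distinct, then $U$ and $\cS$ generate the free product $U*F(\cS)$.
\item If $\cS$ has two elements, then it is always a basis of a free group.
\end{enumerate}
\end{theorem}

The proof does not use the common fixed point, and so it also gives an analogue of White's theorem for a general polynomial.

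\begin{theorem}[\ref{cor:white}]
Let $f$ be a real Morse polynomial of degree at least $12$ with positive leading coefficient. As germs at $+\infty$, the increasing affine maps and $f$ generate the free product $\Aff^+(\R)*\Z$. In particular, $x+1$ and $f$ generate a free group of rank two.
\end{theorem}

\subsection{Chains}
Applying the letters of a word one at a time produces a sequence of algebraic functions $x_0,\dots,x_n$, which we call a \emph{chain} (see \ref{def:chain}). The above theorems are consequences of the following.

\begin{theorem}[\ref{thm:main}, \ref{cor:forest}]\label{intro:main}
Let $x_0,\dots,x_n$ be a reduced chain, whose letters have degree at least $12$ and are either all Morse polynomials or all simple rational functions. Set $F_j=\C(x_0,\dots,x_j)$.
\begin{enumerate}
\item At each inverse letter, the extension $F_{j+1}/F_j$ is nontrivial and has full symmetric monodromy.
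\item The $F_j$ are the only fields between $F_0$ and $F_n$.
\item The fields $\C(x_0),\dots,\C(x_n)$ are pairwise distinct.
\end{enumerate}
\end{theorem}

The plan of controlling the subfields of $F_n$ by induction on the word is that of White and Cohen \cite{W,C}. For words in which all exponents have the same sign, large monodromy groups were obtained by K\"onig--Neftin \cite{KN} and K\"onig--Neftin--Rosenberg \cite{KNR}, and we follow them in using subdirect products of alternating groups. Decompositions of iterates of simple rational functions were studied by Pakovich \cite{Pak}.

When the signs are mixed, critical values can return to critical values along arbitrarily long words, and no Zariski open condition prevents this. We deal with it in two steps. A determinant count, in the spirit of Nevanlinna's theorems on shared values, shows that two configurations of roots which collide together often enough must agree (\ref{prop:rigid}). This controls two consecutive inverse letters. Reading the chain backwards then shows that the rest of the word cannot destroy this information.

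\subsection{Low Degree}
The bound $12$ comes from the inequality $(9/11)^2>2/3$, and we do not claim that it is optimal. Some bound is needed, as \ref{ex:poly} and \ref{ex:rat} give relations in degrees $2$ and $3$. We do not classify the free pairs of small degree, but we settle the first case.

\begin{theorem}[\ref{thm:low}]
The germs $z+z^2$ and $z+z^3$ generate a free group of rank two.
\end{theorem}

\subsection*{Conventions}
All fields have characteristic zero.
\begin{enumerate}
\item The \emph{monodromy group} of a finite extension $L/K$ is the Galois group of its Galois closure, acting on the $K$-embeddings of $L$.
\item For a rational function $f$, the \emph{roots} of $f(X)=t$ are taken in a fixed algebraically closed field containing $t$.
\item In a word $s_n\circ\dots\circ s_1$, the \emph{first} letter is $s_1$ and the \emph{last} is $s_n$.
\end{enumerate}

\section{Preliminaries}

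\subsection{Group-Theoretic Preliminaries}
We use the following standard facts for $m\geq 7$. The normal subgroups of $S_m$ are $1$, $A_m$ and $S_m$. Every automorphism of $A_m$ or $S_m$ is conjugation by an element of $S_m$, and every subgroup of index $m$ in $S_m$ is a point stabiliser. We also need Scott's lemma.

\begin{lemma}\cite[p.~328]{S}\label{lem:scott}
Suppose that a subgroup of a finite product of nonabelian finite simple groups surjects onto each factor. Then either it is the whole product, or its projection to some pair of factors is the graph of an isomorphism.
\end{lemma}

The next observation will be used twice.

\begin{lemma}\label{lem:normal}
Let $W_0\supseteq\dots\supseteq W_s$ be finite groups such that each $W_q$ induces the full symmetric group on $W_q/W_{q+1}$. Let $B$ be a normal subgroup of $W_0$ which is a direct product of at least two nonabelian simple groups. If $W_s$ permutes these factors transitively, then $B\subseteq W_s$.
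\end{lemma}
\begin{proof}
Suppose that $B\subseteq W_q$ with $q<s$. By transitivity, $B$ is a minimal normal subgroup of $W_q$. Its image in the symmetric group on $W_q/W_{q+1}$ is therefore normal, and either trivial or isomorphic to $B$. A symmetric group has at most one nonabelian composition factor, so the image is trivial. Thus $B\subseteq W_{q+1}$.
\end{proof}

The following reduces the subfields of a tower to a question about two consecutive floors.

\begin{lemma}\label{lem:tower}
Let $K_0\subset\dots\subset K_r$ be fields such that $K_i/K_{i-1}$ has degree $m_i\geq 5$ and monodromy group $S_{m_i}$. Suppose that for $1\leq i<r$ the monodromy group of $K_{i+1}/K_{i-1}$, viewed in $S_{m_{i+1}}\wr S_{m_i}$, contains $(A_{m_{i+1}})^{m_i}$. Then every field between $K_0$ and $K_r$ is one of the $K_i$.
\end{lemma}
\begin{proof}
We induct on $r$, the case $r\leq 1$ being clear. Let $M$ be another intermediate field. By induction $M\not\subseteq K_{r-1}$ and $M\not\supseteq K_1$. Again by induction, $M\cap K_{r-1}=K_0$ and $MK_1=K_r$. The same then holds for any field $M'$ with $K_0\subsetneq M'\subseteq M$, so we may assume that $M$ is minimal over $K_0$.

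Let $G$ be the monodromy group of $K_r/K_0$, and let $G_i$ and $H$ be the subgroups fixing $K_i$ and $M$. Then $H$ is maximal, $H\cap G_1=G_r$, and $G_r$ contains no nontrivial normal subgroup of $G$. Hence any nontrivial normal subgroup $Z$ of $G$ with $Z\subseteq G_1$ is not contained in $H$, and so
\begin{equation}\label{eq:ZH}
G=ZH,\qquad G_1=Z(H\cap G_1)=ZG_r.
\end{equation}
Since $G_r\subseteq G_2\neq G_1$, no such $Z$ lies in $G_2$. Therefore $G$ is the monodromy group of $K_2/K_0$, and \eqref{eq:ZH} applies to $Z=(A_{m_2})^{m_1}$.

Let $B$ be the product of the $m_1-1$ factors of $Z$ other than the one indexed by the inclusion of $K_1$. The group $G_1$ permutes these factors transitively, hence so does $G_r$ by \eqref{eq:ZH}. Applying \ref{lem:normal} to $G_1\supseteq\dots\supseteq G_r$ gives $B\subseteq G_r\subseteq H$. But by \eqref{eq:ZH}, $H$ permutes all the factors of $Z$ transitively. Thus $Z\subseteq H$, a contradiction.
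\end{proof}

\subsection{Geometric Preliminaries}
We treat polynomials and rational functions in parallel.

\begin{notation}\label{not:types}
Until the end of \S\ref{sec:free}, we work in one of two settings.
\begin{enumerate}
\item In \emph{Type P}, $\cM$ is the set of Morse polynomials of degree at least $12$, $\Gamma=\Aff(\C)$, and $\kappa=1$.
\item In \emph{Type R}, $\cM$ is the set of simple rational functions of degree at least $12$, $\Gamma=\PGL_2(\C)$, and $\kappa=2$.
\end{enumerate}
A point of $\mathbb{P}^1$ is \emph{ordinary} unless we are in Type P and it is $\infty$. A point of a cover of $\mathbb{P}^1$ is ordinary if its image is.
\end{notation}

The set $\cM$ is stable under composition with $\Gamma$ on either side. By Riemann--Hurwitz, a map of degree $e$ (polynomial, in Type P) has total ramification $\kappa(e-1)$ at ordinary points. In particular, a fibre of $f\in\cM$ over an ordinary point has at most one multiple point, and that point is double.

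\begin{lemma}\label{lem:basic}
Let $f\in\cM$ have degree $m$, let $t$ be transcendental over $\C$, and let $L$ be the splitting field of $f(X)=t$ over $\C(t)$.
\begin{enumerate}
\item $L/\C(t)$ has group $S_m$, and has $\kappa(m-1)$ ordinary branch points.
\item If $x$ is a root, then $L/\C(x)$ has group $S_{m-1}$, and has $\kappa(m-1)(m-2)$ ordinary branch points.
\item There is no field strictly between $\C(t)$ and $\C(x)$. If $x'\neq x$ is another root, then $\C(x)\cap\C(x')=\C(t)$.
\end{enumerate}
In \textup{(1)} and \textup{(2)}, the inertia groups over these branch points are generated by transpositions.
\end{lemma}
\begin{proof}
The group is transitive, and is generated by the inertia groups at ordinary points. These are generated by transpositions, so the group is $S_m$. This gives (1) and (3). The ordinary branch points in (2) are the $m-2$ simple points in each of the $\kappa(m-1)$ ordinary critical fibres.
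\end{proof}

\subsection{Chains}
Fix an algebraically closed field $\Omega\supsetneq\C$.

\begin{definition}\label{def:chain}
A \emph{chain} of length $n$ is a sequence $x_0,\dots,x_n$ in $\Omega\setminus\C$ such that each step $(x_j,x_{j+1})$ is either
\begin{enumerate}
\item \emph{direct}, meaning that $x_{j+1}=f(x_j)$ for some $f\in\cM$, or
\item \emph{inverse}, meaning that $x_j=f(x_{j+1})$ for some $f\in\cM$.
\end{enumerate}
The chain is \emph{reduced} if $\C(x_{j-1})\neq\C(x_{j+1})$ for $0<j<n$.
\end{definition}

Segments and reversals of reduced chains are reduced. If $\C(x_i)=\C(x_j)$, then $x_j=\gamma(x_i)$ with $\gamma\in\Gamma$. In Type P, this holds because each member of a chain is integral over the ring generated by $\C$ and any other member.

\begin{definition}
An inverse step $x_j=f(x_{j+1})$ of a reduced chain is a \emph{turn} if $j\geq1$ and $\C(x_{j-1})=\C(x')$ for some root $x'$ of $f(X)=x_j$. The \emph{root set} of an inverse step consists of all roots of $f(X)=x_j$, with $x'$ removed if the step is a turn.
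\end{definition}

A turn is always preceded by a direct step. A root set has at least $11$ elements, and it contains $x_{j+1}$ since the chain is reduced.

\section{Rigidity of Root Configurations}

This section proves the estimate on which \S\ref{sec:galois} rests. Let $F$ be a function field in one variable over $\C$, let $v,w\in F\setminus\C$, and write $\deg v=[F:\C(v)]$. In Type P, assume that the polar divisors of $v$ and $w$ are proportional. Ordinary points are defined using $v$, or equivalently $w$.

\begin{prop}\label{prop:rigid}
Let $l,k\in\cM$ and $\mu\geq5$. Let $\xi_1,\dots,\xi_\mu$ be distinct roots of $l(X)=v$, and let $\eta_1,\dots,\eta_\mu$ be distinct roots of $k(X)=w$. Suppose that together they generate a Galois extension of $F$, whose group $G$ permutes the pairs $(\xi_i,\eta_i)$ and contains $A_\mu$. Let $b$ be the number of ordinary places of $F$ whose inertia is generated by a transposition. If
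\begin{equation}\label{eq:rigid}
b>\frac{\kappa}{3}\,\mu(\mu-1)\left(\frac{\deg v}{\deg l}+\frac{\deg w}{\deg k}\right),
\end{equation}
then $\C(v)=\C(w)$.
\end{prop}
\begin{proof}
Let $Z$ be the smooth projective curve of the extension. On $Z$, each $\xi_i$ has degree $\delta=|G|\deg v/\deg l$, and each $\eta_i$ has degree $\delta'=|G|\deg w/\deg k$. Since $G$ is $2$-transitive, for each $i\neq j$ there are exactly
\[
s=\frac{b\,|G|}{\mu(\mu-1)}
\]
ordinary points of $Z$ whose stabiliser is generated by $(ij)$. At these points $\xi_i=\xi_j$ and $\eta_i=\eta_j$. Different pairs $\{i,j\}$ give disjoint sets of points, and \eqref{eq:rigid} says that $3s>\kappa(\delta+\delta')$.

At any ordinary point, at most one pair of the $\xi_i$ take equal values, and likewise for the $\eta_i$. Since $\mu\geq5$, it follows that
\begin{itemize}
\item[$(*)$] at each ordinary point there are three indices for which the values of the $\xi_i$ are distinct, and the values of the $\eta_i$ are distinct.
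\end{itemize}
We claim that there is $\gamma\in\Gamma$ with $\eta_i=\gamma(\xi_i)$ for all $i$. The two types are treated separately.

(1) \emph{Type R.} Choose four indices. In homogeneous coordinates, the determinant with rows $(1,\xi_i,\eta_i,\xi_i\eta_i)$ is a section of a line bundle of degree $4(\delta+\delta')$ on $Z$. It vanishes at $6s>4(\delta+\delta')$ points, so it is zero. Hence the four $\xi_i$ and the four $\eta_i$ have the same cross-ratio.

As the indices were arbitrary, there is $\gamma\in\PGL_2(\C(Z))$ with $\eta_i=\gamma(\xi_i)$ for all $i$. A M\"obius map is determined by its effect on three points, so by $(*)$ the rational map $\gamma\colon Z\dashrightarrow\PGL_2(\C)$ is regular. Its source is projective and its target is affine, so it is constant.

(2) \emph{Type P.} All the $\xi_i$ have the same polar divisor, as do all the $\eta_i$. Thus, for any three indices, the determinant with rows $(1,\xi_i,\eta_i)$ has at most $\delta+\delta'$ poles, counted with multiplicity. It vanishes at $3s>\delta+\delta'$ points, so it is zero. Hence there are $a,c\in\C(Z)$ with $\eta_i=a\xi_i+c$ for all $i$.

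Since $a=(\eta_i-\eta_j)/(\xi_i-\xi_j)$ for all $i\neq j$, by $(*)$ it has neither zeros nor poles at ordinary points. Near a point $Q$ which is not ordinary, we can write
\[
\xi_i=\zeta_i\tau+O(1),\qquad \eta_i=\zeta_i'\tau'+O(1).
\]
Here $\tau$ and $\tau'$ have poles at $Q$, the $\zeta_i$ are distinct roots of unity, and so are the $\zeta'_i$. Thus $a$ has the same order at $Q$ as $\eta_1/\xi_1$. Since the polar divisors of $v$ and $w$ are proportional, the sign of this order is independent of $Q$. So $a$ has no zeros or no poles, and $a\in\C^*$.

It follows that $c$ is regular at ordinary points. At $Q$, the function $\tau'/\tau$ has a value $\rho\in\C^*$, the function $c/\tau$ has a value $c_0\in\C$, and $\rho\zeta'_i=a\zeta_i+c_0$ for all $i$. These $\mu$ distinct numbers lie on a circle with centre $0$ and on a circle with centre $c_0$. Hence $c_0=0$ and $\zeta_i'=(a/\rho)\zeta_i$, which gives
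\[
c=a\zeta_i(\tau'/\rho-\tau)+O(1)\quad\text{for all } i.
\]
Comparing two values of $i$ shows that $\tau'/\rho-\tau$ is regular at $Q$, and therefore so is $c$. Thus $c$ is constant, proving the claim.

In both types, $w=k(\gamma(\xi_i))$ for all $i$. By \ref{lem:basic}(3), $w\in\C(\xi_1)\cap\C(\xi_2)=\C(v)$. In the same way $v\in\C(w)$.
\end{proof}

\section{Galois Groups of Chains}\label{sec:galois}

We compute the monodromy of one inverse step in \S\ref{sec:one}, and of two consecutive inverse steps in \S\ref{sec:two}. In \S\ref{sec:all} we deduce \ref{intro:main}.

\subsection{One inverse step}\label{sec:one}

\begin{notation}\label{not:hook}
A \emph{hook} is a reduced chain $y=y_0,y_1,\dots,y_r,x$ consisting of $r\geq0$ direct steps followed by one inverse step $y_r=l(x)$. We attach to it the following data.
\begin{enumerate}
\item The function $u$ with $y_r=u(y)$, and the degrees $d=\deg u$ and $m=\deg l$.
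\item The root set $R$ of the last step, and its size $\mu\in\{m-1,m\}$.
\item The Galois extension $E=\C(y,R)$ of $\C(y)$, and its number $b$ of ordinary branch points.
\end{enumerate}
\end{notation}

The following shows that, whatever coincidences occur among critical values, a hook keeps most of its expected ramification.

\begin{lemma}\label{lem:hook}
Every hook has the following properties.
\begin{enumerate}
\item The inertia groups of $E/\C(y)$ over its ordinary branch points are generated by transpositions, and
\begin{equation}\label{eq:branch}
b>\frac{9}{11}\,\kappa\,\mu(\mu-1)\,\frac{d}{m}.
\end{equation}
\item $\Gal(E/\C(y))=S_\mu$.
\item If $r\geq1$, then $E$ is not the splitting field of $k(X)=y$ for any $k\in\cM$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Set $y_*=y_{r-1}$ if the last step is a turn, and $y_*=y_r$ otherwise. Then $E/\C(y)$ is the base change of $\C(y_*,R)/\C(y_*)$ along a map of degree $e$, where $e=d/m$ for a turn and $e=d$ otherwise. By \ref{lem:basic}, the latter extension has $\beta\geq11\kappa$ ordinary branch points, each with inertia generated by a transposition. In both cases $\beta e=\kappa\mu(\mu-1)d/m$.

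Inertia groups can only shrink under base change, and they are unchanged at unramified preimages. A ramification index $\nu\geq2$ satisfies $\nu\leq2(\nu-1)$. Hence, by Riemann--Hurwitz, the number of unramified preimages of the $\beta$ branch points is at least
\[
\beta e-2\kappa(e-1)>(\beta-2\kappa)e\geq\tfrac{9}{11}\beta e.
\]

(2),\,(3) We first show that (2) implies (3) for a given hook. If $r\geq1$ then $\mu d/m\geq11$, so $b>\kappa(\mu-1)$ by \eqref{eq:branch}. But a splitting field of $k(X)=y$ with group $S_\mu$ has exactly $\kappa(\mu-1)$ ordinary branch points.

We now prove (2) by induction on $r$. If $r=0$, or if $r=1$ and the last step is a turn, it is \ref{lem:basic}. Otherwise the hook $y_1,\dots,y_r,x$ has the same root set, and by induction $E'=\C(y_1,R)$ has group $S_\mu$ over $\C(y_1)$. Write $y_1=h(y)$. By \ref{lem:basic}(3), either $E'\cap\C(y)=\C(y_1)$, which gives (2), or $y\in E'$.

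In the second case $E'$ contains the splitting field of $h(X)=y_1$. The two fields are equal, since the proper quotients of $S_\mu$ have order at most two. By (3) for the shorter hook, $r=1$. Then $\C(y)$ has degree $m$ over $\C(y_1)$ and lies in the splitting field of $l(X)=y_1$, so it is generated by a root. This makes the last step a turn, a contradiction.
\end{proof}

\subsection{Two inverse steps}\label{sec:two}
The next result is the only place where \ref{prop:rigid} is used.

\begin{prop}\label{prop:two}
Consider a hook as in \textup{\ref{not:hook}}. Let $t=k(y)$, where $k\in\cM$ has degree $p$, and suppose that $u(y)\notin\C(t)$. Then the monodromy group of $\C(y,x)/\C(t)$, viewed in $S_\mu\wr S_p$, contains $(A_\mu)^p$.
\end{prop}
\begin{proof}
Let $y=y^{(1)},\dots,y^{(p)}$ be the roots of $k(X)=t$, and let $L$ be the field that they generate over $\C$. Let $R^{(a)}$ be the conjugate of $R$ over $y^{(a)}$. Then $N=L(R^{(1)},\dots,R^{(p)})$ is the Galois closure of $\C(y,x)/\C(t)$, and $V=\Gal(N/L)$ is a subgroup of $(S_\mu)^p$.

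(1) We first claim that each projection of $V$ to $S_\mu$ contains $A_\mu$.

By symmetry it suffices to consider the first projection, whose image is $\Gal(E/E\cap L)$. This is normal in $S_\mu$, so if the claim fails then $E\subseteq L$. By \ref{lem:basic}(2), this forces
\[
E=L,\qquad \mu=p-1,\qquad b=\kappa\mu(\mu-1).
\]
Since all automorphisms of $S_\mu$ are inner, there is an equivariant bijection between $R$ and $\{y^{(2)},\dots,y^{(p)}\}$. Take $F=\C(y)$, $v=u(y)$ and $w=t$ in \ref{prop:rigid}. By \eqref{eq:branch}, the right-hand side of \eqref{eq:rigid} is
\[
\frac{\kappa}{3}\mu(\mu-1)\Bigl(\frac dm+1\Bigr)<\frac{11}{27}\,b+\frac13\,b<b.
\]
Hence $\C(u(y))=\C(t)$, contrary to assumption.

(2) By (1), the commutator subgroup $V'$ is a subgroup of $(A_\mu)^p$ which surjects onto each factor. We claim that $V'=(A_\mu)^p$.

If not, then by \ref{lem:scott} its projection to some pair of factors is the graph of an automorphism. Since $\Gal(L/\C(t))=S_p$, we may take the first two factors. Number the elements $\xi_i$ of $R^{(1)}$ and $\eta_i$ of $R^{(2)}$ so that this graph is the diagonal.

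Set $F=\C(y^{(1)},y^{(2)})$. The image of $\Gal(N/F)$ in $S_\mu\times S_\mu$ contains and normalises the diagonal $A_\mu$, so it lies in the diagonal $S_\mu$. In other words, it permutes the pairs $(\xi_i,\eta_i)$. We are thus in the setting of \ref{prop:rigid}, with both maps equal to $l$, and with $v=u(y^{(1)})$ and $w=u(y^{(2)})$. These have degree $(p-1)d$, and in Type P they have the same polar divisor.

The extension $F/\C(y)$ has degree $p-1$. By \ref{lem:basic}(2), it has at least $p-3$ unramified places over each ordinary point. So by \ref{lem:hook}(1), at least $(p-3)b$ ordinary places of $F$ have inertia generated by a transposition. Since $p\geq12$, we have $p-3\geq\frac9{11}(p-1)$, and \eqref{eq:branch} gives
\[
(p-3)b>\frac{81}{121}\,\kappa\mu(\mu-1)\frac{(p-1)d}{m}>\frac{\kappa}{3}\,\mu(\mu-1)\cdot\frac{2(p-1)d}{m}.
\]
This is \eqref{eq:rigid}, and therefore $u(y^{(2)})\in\C(u(y^{(1)}))\subseteq\C(y)$.

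Applying $\Gal(L/\C(y))$ gives $u(y^{(2)})=u(y^{(3)})$. Applying $\Gal(L/\C(t))$ then shows that all the $u(y^{(a)})$ are equal. Thus $u(y)\in\C(t)$, again contrary to assumption.
\end{proof}

\subsection{Arbitrary chains}\label{sec:all}
We now come to the main result. Its induction alternates between a chain and the reversals of its initial segments.

\begin{theorem}\label{thm:main}
Let $x_0,\dots,x_n$ be a reduced chain, and set $F_j=\C(x_0,\dots,x_j)$.
\begin{enumerate}
\item If $(x_j,x_{j+1})$ is an inverse step, then the conjugates of $x_{j+1}$ over $F_j$ are the elements of its root set. The monodromy group of $F_{j+1}/F_j$ is the full symmetric group on this set.
\item Every field between $F_0$ and $F_n$ is one of the $F_j$.
\end{enumerate}
\end{theorem}
\begin{proof}
We induct on $n$, the case $n=0$ being trivial. The inductive hypothesis has two consequences.

(a) \emph{Proposition \textup{\ref{prop:two}} applies to every reduced chain $t,y_0,\dots,y_r,x$ of length at most $n$ which consists of an inverse step followed by a hook.}

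Indeed, suppose that $y_r\in\C(t)$. Then $\C(y_r)\subseteq\C(t)\subsetneq\C(y_0)$. By (2) for the shorter chain $y_r,\dots,y_0$, we have $\C(t)=\C(y_i)$ for some $i\geq1$. By \ref{lem:basic}(3), $i=1$, which contradicts reducedness.

(b) \emph{For each $j<n$, the fields between $\C(x_j)$ and $F_j$ form a tower
\[
\C(x_j)=K_0\subsetneq K_1\subsetneq K_2\subsetneq\cdots,
\]
in which each step has full symmetric monodromy.}

This is the theorem for the reversed chain $x_j,\dots,x_0$. The field $K_q$ is generated by that chain up to and including its $q$th inverse step.

(1) By induction, we need only consider $j=n-1$. Write $x_j=f(x_{j+1})$ with $\deg f=m$, and let $L$ be the splitting field of $f(X)=x_j$ over $\C(x_j)$. Then $L\cap F_j=K_s$ for some $s$, and $\Gal(LF_j/F_j)=\Gal(L/K_s)$. It suffices to show that $s=1$ if the step is a turn, and $s=0$ otherwise.

Suppose that $s\geq1$. The Galois closure of $K_1/K_0$ is the field $E$ of the first hook of $x_j,\dots,x_0$. It lies in $L$, so it equals $L$ by \ref{lem:hook}(2). By \ref{lem:hook}(3), this hook has no direct steps. Hence $K_1=\C(x_{j-1})$ is a subfield of $L$ of degree $m$ over $K_0$, so it is generated by a root, and our step is a turn. Conversely, for a turn it is clear that $K_1=\C(x_{j-1})\subseteq L$.

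Finally, if $s\geq2$, then by (a) the monodromy group of $K_2/K_0$ has a normal subgroup $(A_\mu)^m$ with $\mu\geq11$. This is impossible in a quotient of $S_m$.

(2) Direct steps do not enlarge $F_j$. By (1) and \ref{lem:tower}, it suffices to consider two inverse steps $(x_i,x_{i+1})$ and $(x_j,x_{j+1})$, where $i<j$ and all steps between them are direct. Write $I$ for the root set of the first, and $\mu$ for the size of the root set of the second. We must show that the monodromy group of $F_{j+1}/F_i$ contains $(A_\mu)^{I}$.

The segment $x_{i+1},\dots,x_{j+1}$ is a hook. Its last step has the same root set as in the full chain, since a turn cannot follow an inverse step. Write $x_i=k(x_{i+1})$, and let $N$ be the Galois closure of $\C(x_{i+1},x_{j+1})/\C(x_i)$. By (a), its Galois group contains a product of copies of $A_\mu$, indexed by all the roots of $k(X)=x_i$. Let $B$ be the product of the factors indexed by $I$.

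Now use (b) with $i$ in place of $j$. Write $N\cap F_i=K_s$, and set $W_q=\Gal(N/K_q)$ for $q\leq s$. Let $q_0=1$ if the step $(x_i,x_{i+1})$ is a turn, and $q_0=0$ otherwise. For a turn, $K_1$ is generated by the root omitted from $I$. Thus in both cases $q_0\leq s$, and $B$ is a normal subgroup of $W_{q_0}$.

By (1), the group $W_s=\Gal(NF_i/F_i)$ is transitive on $I$. Applying \ref{lem:normal} to $W_{q_0}\supseteq\dots\supseteq W_s$ gives $B\subseteq\Gal(NF_i/F_i)$. Since $F_{j+1}=F_i(x_{i+1},x_{j+1})$, this is what was required.
\end{proof}

\begin{cor}\label{cor:forest}
In a reduced chain, the fields $\C(x_0),\dots,\C(x_n)$ are pairwise distinct.
\end{cor}
\begin{proof}
Take a counterexample of minimal length $n$. Then $n\geq3$ and $\C(x_n)=\C(x_0)$, whilst $\C(x_0),\dots,\C(x_{n-1})$ are distinct. Since $\cM$ is stable under $\Gamma$, we may assume that $x_n=x_0$. Then
\[
x_0,x_1,\dots,x_{n-1},x_0,x_1,\dots,x_{n-1},x_0
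\]
is a reduced chain. A direct step strictly decreases the field $\C(x_j)$, so the second half contains an inverse step. That step adjoins an element which has already appeared, contradicting \ref{thm:main}(1).
\end{proof}

\section{Free Groups and Free Products}\label{sec:free}

\subsection{Groups of germs}
It remains to turn words into chains.

\begin{notation}\label{not:groups}
Let $\cG$ be one of the following groups, and set $\Gamma_0=\Gamma\cap\cG$.
\begin{enumerate}
\item $\cG=\Diff_1(\C,0)$ in Type P. Here $\Gamma_0=1$.
\item $\cG=\Diff_1(\C,0)$ in Type R. Here $\Gamma_0=U$.
\item $\cG$ is the group of germs at $+\infty$ of real semialgebraic functions tending to $+\infty$, in Type P. Here $\Gamma_0=\Aff^+(\R)$.
\end{enumerate}
\end{notation}

In each case $\Gamma_0$ is torsion-free, and $\cG$ lies in a field of germs. We take $\Omega$ to be the algebraic closure of this field.

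\begin{theorem}\label{thm:free}
Let $\cS\subseteq\cM\cap\cG$ be such that the double cosets $\Gamma_0f\Gamma_0$, for $f\in\cS$, are distinct. Then the natural homomorphism $\Gamma_0*F(\cS)\to\cG$ is injective.
\end{theorem}
\begin{proof}
An element of the free product outside $\Gamma_0$ has the form
\[
\gamma_nf_n^{\epsilon_n}\cdots\gamma_1f_1^{\epsilon_1}\gamma_0,
\]
where $n\geq1$, $\gamma_j\in\Gamma_0$, $f_j\in\cS$ and $\epsilon_j=\pm1$. Moreover, $\gamma_j\neq1$ whenever $f_{j+1}=f_j$ and $\epsilon_{j+1}=-\epsilon_j$. The germs $x_j=\gamma_jf_j^{\epsilon_j}\cdots f_1^{\epsilon_1}\gamma_0$ form a chain, and we claim that it is reduced.

If $\C(x_{j-1})=\C(x_{j+1})$, then $\epsilon_{j+1}=-\epsilon_j$ and the germ $\gamma=f_{j+1}^{-\epsilon_j}\gamma_jf_j^{\epsilon_j}$ lies in $\Gamma_0$. Thus either $\gamma_jf_j=f_{j+1}\gamma$ or $f_{j+1}\gamma_j=\gamma f_j$. By the assumption on double cosets, $f_{j+1}=f_j$. Then $\gamma_j$ permutes either the critical values or the critical points of $f_j$. There are at least three of each, so $\gamma_j$ has finite order. Hence $\gamma_j=1$, a contradiction.

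By \ref{cor:forest}, $\C(x_n)\neq\C(x_0)$, and so $x_n$ is not the identity germ.
\end{proof}

The three cases of \ref{not:groups} give the results stated in the introduction.

\begin{cor}\label{cor:poly}
The Morse polynomials in $z+z^2\C[z]$ of degree at least $12$ form a basis of a free subgroup of $\Diff_1(\C,0)$.
\end{cor}
\begin{proof}
In \ref{not:groups}(1), the double cosets are singletons.
\end{proof}

\begin{cor}\label{cor:rational}
Any two distinct simple rational functions $f$, $g$ of degree at least $12$, both tangent to the identity, form a basis of a free subgroup of $\Diff_1(\C,0)$.
\end{cor}
\begin{proof}
If $g\notin UfU$, this is \ref{thm:free}. Otherwise, by \ref{thm:free}, both lie in the free product $U*\langle f\rangle$. There the centraliser of $f$ is $\langle f\rangle$, which meets $UfU$ only in $f$. So $f$ and $g$ do not commute.

By the theorems of Kurosh and Grushko, a two-generator subgroup of a free product of torsion-free abelian groups is abelian or free of rank two. Finally, any two generators of a free group of rank two form a basis.
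\end{proof}

\begin{cor}\label{cor:white}
If $f$ is a real Morse polynomial of degree at least $12$ with positive leading coefficient, then $\Aff^+(\R)$ and $f$ generate the free product $\Aff^+(\R)*\Z$ as germs at $+\infty$.
\end{cor}
\begin{proof}
Take $\cS=\{f\}$ in \ref{not:groups}(3).
\end{proof}

\subsection{Examples}

\begin{example}
The critical points of $z+z^m$ are the $m-1$ solutions of $mc^{m-1}=-1$. The corresponding critical values are $(m-1)c/m$, so this polynomial is Morse. By \ref{cor:poly},
\[
z+z^{12},\quad z+z^{13},\quad z+z^{14},\quad\dots
\]
is a basis of a free group of power series with integer coefficients. This also shows that, for any $m_1,\dots,m_r\geq12$, the tuples in $z+z^2\C[z]$ of these degrees which are free bases contain a nonempty Zariski open set.
\end{example}

\begin{example}
The maps $x+1$ and $x+x^{13}$ are real-analytic diffeomorphisms of $\R$. By \ref{cor:white}, they generate a free group of rank two.
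\end{example}

\section{Low Degree}

\subsection{The pair $z+z^2$, $z+z^3$}
Set $f=z+z^2$ and $g=z+z^3$. Their monodromy groups are solvable, so \S\ref{sec:galois} does not apply. Instead, we use the fact that every word in $f$ and $g$ is a power series with integer coefficients.

\begin{notation}
Let $\cO=\Z[\sqrt{-1}]$ and $K=\Q(\sqrt{-1})$. Set $\Delta_f(X)=1+4X$ and $\Delta_g(X)=4+27X^2$. Their roots are the finite critical values of $f$ and $g$ respectively, and
\begin{equation}\label{eq:disc}
\Delta_f(f(Y))=f'(Y)^2,\qquad \Delta_g(g(Y))=g'(Y)^2(3Y^2+4).
\end{equation}
A \emph{positive word} is a possibly empty composite of copies of $f$ and $g$.
\end{notation}

We need two facts about positive words.

\begin{lemma}\label{lem:positive}
Let $u$ be a positive word, and let $h,k\in\{f,g\}$.
\begin{enumerate}
\item If $u$ does not have last letter $k$, then $\Delta_k\circ u$ has no repeated root.
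\item If $u$ does not have first letter $h$, and $\alpha\neq0$ is a root of $h$, then $u(\alpha)\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to show that $u$ and $k$ have no finite critical value in common. Let $p=\deg k$, and fix a $p$-adic absolute value on $\overline{\Q}$. The critical values of $k$ all have the same absolute value $\rho>1$. Those of the other letter have absolute value at most $1$.

Both letters preserve the closed unit disc, and at least square any absolute value greater than $1$. A critical value of $u$ is the image of a critical value of one of its letters under all the later letters. Since $k$ is not last, its absolute value is at most $1$ or at least $\rho^2$.

(2) This is clear if $u$ is empty. Otherwise, the first letter sends $\alpha$ to $g(-1)=-2$ or to $f(\pm\sqrt{-1})=-1\pm\sqrt{-1}$. These are nonzero elements of the prime ideal $(1+\sqrt{-1})$ of $\cO$. Both $z(1+z)$ and $z(1+z^2)$ preserve the set of such elements.
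\end{proof}

The following takes the place of \ref{thm:main}(1).

\begin{prop}\label{prop:low}
Let $s_n\circ\dots\circ s_1$ be a reduced word in $f^{\pm1}$ and $g^{\pm1}$. Define $x_j\in\Z[[z]]$ by $x_0=z$ and $x_j=s_j\circ x_{j-1}$, and set $F_j=K(x_0,\dots,x_j)$. If $s_{j+1}=k^{-1}$ with $k\in\{f,g\}$, then $x_{j+1}\notin F_j$.
\end{prop}
\begin{proof}
Suppose that $j$ is the least index for which this fails. There are two cases.

(1) \emph{There is no earlier inverse letter.} Then $F_j=K(z)$, and $x_j=u(z)$ for a positive word $u$ whose last letter is not $k$. The rational function $Y=x_{j+1}$ satisfies $k(Y)=u(z)$, so it is a nonconstant polynomial. By \eqref{eq:disc}, $k'(Y)^2$ divides $\Delta_k\circ u$, contradicting \ref{lem:positive}(1).

(2) \emph{The previous inverse letter is $s_{i+1}=h^{-1}$.} Set $y=x_{i+1}$. Then $F_j=F_i(y)$ and $x_j=u(y)$, where $u$ is a positive word whose first letter is not $h$ and whose last letter is not $k$.

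The roots of $h$ are simple and lie in $\cO$. By Hensel's lemma, $h(X)-x_i$ splits over $K[[z]]$, and the constant terms of its roots are the distinct roots of $h$. The root with constant term $0$ is $y$. By the minimality of $j$ we have $y\notin F_i$, and so $y$ has an $F_i$-conjugate $\alpha+t$, where $\alpha\neq0$ is a root of $h$ and $t\in zK[[z]]$.

Since $x_i=h(\alpha+t)$ has order one, $K[[z]]=K[[t]]$, and moreover $x_i\in t\cO[[t]]$. Each of $x_0,\dots,x_i$ is a power series in $x_i$ with integer coefficients, so they all lie in $\cO[[t]]$. Hence the $F_i$-embedding
\[
\sigma\colon F_j\to K((t)),\qquad y\mapsto\alpha+t,
\]
takes values in the fraction field of $\cO[[t]]$. The element $Y=\sigma(x_{j+1})$ satisfies the monic equation
\[
k(Y)=u(\alpha+t).
\]
As $\cO$ is a principal ideal domain, $\cO[[t]]$ is a unique factorisation domain. Thus $Y\in\cO[[t]]$.

We claim that $k'(Y)$ is a unit. Let $D(t)=\Delta_k(u(\alpha+t))\in\cO[t]$, and suppose that a prime $q$ of $\cO[[t]]$ divides $k'(Y)$. By \eqref{eq:disc}, $q^2$ divides $D$. So $q$ divides $D$ and $dD/dt$, and hence their resultant, which is a nonzero element of $\cO$ by \ref{lem:positive}(1). Primes of $\cO$ stay prime in $\cO[[t]]$, so $q$ is associate to a prime of $\cO$. But $u$ is monic and the coefficients of $\Delta_k$ are coprime, so no prime of $\cO$ divides $D$. This proves the claim.

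Let $\beta\in\cO$ be the constant term of $Y$, so that $k'(\beta)\in\{\pm1,\pm\sqrt{-1}\}$. If $k=f$, this forces $1+2\beta=\pm1$, and so $\beta\in\{0,-1\}$. If $k=g$, it forces $1+3\beta^2=1$, and so $\beta=0$. In either case $u(\alpha)=k(\beta)=0$, contradicting \ref{lem:positive}(2).
\end{proof}

\begin{theorem}\label{thm:low}
The germs $z+z^2$ and $z+z^3$ form a basis of a free subgroup of $\Diff_1(\C,0)$.
\end{theorem}
\begin{proof}
Otherwise, some nonempty cyclically reduced word $w$ represents the identity. It contains an inverse letter, since a nonempty positive word is a polynomial of degree at least two. The word $w\circ w$ is reduced, and each $x_{j+1}$ in its second half has already appeared in the first half. This contradicts \ref{prop:low}.
\end{proof}

\subsection{Examples}
We finish by showing that \ref{thm:free} is false without a bound on the degree, in both types.

\begin{example}\label{ex:poly}
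The four polynomials in the identity
\[
(z-z^2)\circ(z+6z^2+4z^3)=(z+4z^2-16z^3)\circ(z+z^2)
\]
are Morse and tangent to the identity. Both sides equal $z+5z^2-8z^3-44z^4-48z^5-16z^6$. Up to affine changes of coordinates, this is Ritt's relation $x^2\circ(x^3-2x)=x(x-2)^2\circ x^2$.
\end{example}

\begin{example}\label{ex:rat}
In the coordinate $y=1/z$, the germs $z/(1+z)$ and $z/(1+az^2)$ become $T=y+1$ and $J_a=y+a/y$. The maps $J_1$ and $J_2$ are simple of degree two, and lie in different double cosets of $U$. However,
\[
T^{2}J_1T^{-3}J_2T=T^{-2}J_1T^{3}J_2T^{-1},
\]
since both sides equal $y+\frac{2}{y+1}+\frac{2}{y-1}-\frac1y$.
\end{example}

\end{document}
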